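\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\PT}{PT}
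\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\coker}{coker}

\title[Higher scissors congruence of algebraic polytopes]{Higher scissors congruence groups of algebraic polytopes and Zakharevich's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The higher scissors congruence groups of a geometry govern the homology of its groups of scissors automorphisms. We compute them in every dimension and every degree for polytopes with algebraic coordinates, integrally in Euclidean geometry and rationally in spherical and hyperbolic geometry. In particular, Zakharevich's conjecture that $K_1$ vanishes holds for algebraic polytopes in all dimensions. For real polytopes, we show that no other Euclidean group vanishes outside dimensions $1$ and $3$, and that her conjecture in any one dimension $n\geq 8$ implies the Beilinson--Soul\'e vanishing conjecture for $K_4$ of all fields of characteristic zero.
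\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To Euclidean, hyperbolic or spherical space $X^n\in\{E^n,H^n,S^n\}$, Zakharevich attached a spectrum $K(X^n)$ whose group $K_0$ is the classical scissors congruence group \cite{Zak}. The higher version of Hilbert's third problem asks for the remaining homotopy groups \cite[Problem 1.3]{Mal}. Malkiewich solved it for $n=1$, and for larger $n$ he reduced it to the homology of the discrete isometry group with coefficients in a Steinberg-like module. Kupers, Lemann, Malkiewich, Miller and Sroka showed that $K(X^n)$ computes the homology of the group $\Aut(P)$ of cut-and-paste self-maps of a polytope \cite{KLMMS1}. They then proved Solomon--Tits theorems which extend Malkiewich's reduction to restricted classes of polytopes \cite{KLMMS2}.

Here we carry the computation through, in all dimensions, for the class of polytopes with algebraic coordinates. We first describe the answer. In Section \ref{sec:connection} we turn to arbitrary real polytopes and to the conjecture of Zakharevich that $K_1(E^n)=0$.

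\subsection{Algebraic polytopes}

Let $k=\overline{\Q}\cap\R$, and use the standard models $X^n\subseteq\R^{n+1}$. Let $\cL$ be the collection of non-empty intersections of $X^n$ with linear subspaces defined over $k$, and let $G(X^n)$ be the group of isometries with matrix entries in $k$. An \emph{algebraic polytope} is an $\cL$-polytope in the sense of \cite{KLMMS2}. We write $K(X^n_k)$ for the scissors congruence spectrum of algebraic polytopes under $G(X^n)$, and $\Aut_k(P)$ for the corresponding scissors automorphism groups.

All groups are discrete, and undecorated tensor products are over $\Q$. A superscript $t$ denotes a twist by the determinant, $[d]$ raises degrees by $d$, and $O_m=O(m,k)$.

\begin{definition}
For $m\geq1$ and $j\geq 0$ we define graded vector spaces
\begin{align*}
R_m&=H_*(O_m;\Q^t), & M(H^j)&=H_*(G(H^j);\Q^t),\\
M(S^j)&=H_*^{O_{j+1}}(S^j;\Q^t), & M(E^j)&=\ker\big(H_*(G(E^j);\Q^t)\to H_*(O_j;\Q^t)\big).
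\end{align*}
A \emph{type} of \emph{length} $r\geq0$ is a tuple $\nu=(j;m_1,\dots,m_r)$ with $j\geq0$, $m_i\geq1$ and $j+\sum m_i=n$.
\end{definition}

\subsection{The higher scissors congruence groups}

Each type $\nu$ gives a \emph{higher Dehn invariant} $D_\nu$ on $K_*(X^n_k)\otimes\Q$; see Definition \ref{def:dehn}. In degree zero, $D_{(j;n-j)}$ is the familiar sum of the $j$-dimensional faces tensored with their angles.

\begin{mainthm}\label{thm:A}
For every geometry $X^n$ with $n\geq1$ there is an isomorphism
\[
K_*(X^n_k)\otimes\Q\;\cong\bigoplus_{(j;m_1,\dots,m_r)} M(X^j)[-j]\otimes R_{m_1}[1-m_1]\otimes\dots\otimes R_{m_r}[1-m_r].
\]
More precisely, let $F_r$ be the common kernel of the Dehn invariants of length greater than $r$. Then those of length $r$ identify $F_r/F_{r-1}$ with the sum of the terms of length $r$. The groups $K_i(E^n_k)$ are already rational.
\end{mainthm}

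The factors are explicit. Let $\Sigma$ be the profinite set of embeddings $\sigma\colon k\to\C$, and let $A^\pm$ be the space of locally constant functions $f\colon\Sigma\to\C$ with $f(\bar\sigma)=\pm f(\sigma)$. Put
\[
P_m=\Lambda\big(A^-[3]\oplus A^-[7]\oplus\dots\oplus A^-[4\lfloor\tfrac{m-1}2\rfloor-1]\big),
\]
so that $P_1=P_2=\C$. After extending scalars to $\C$, we show in Section \ref{sec:homology} that
\begin{equation}\label{eq:blocks}
\begin{array}{c|c|c}
 & m\text{ odd} & m\text{ even}\\ \hline
H_*(O_m) & P_m & P_m\otimes_\C\Lambda^{\mathrm{even}}(A^-[m-1])\\
R_m & 0 & P_m\otimes_\C\Lambda^{\mathrm{odd}}(A^-[m-1])\\
M(H^{m-1}) & P_m[m-1] & P_m\otimes_\C\Lambda^{\mathrm{odd}}(A^+[m-1])
\end{array}
\end{equation}
except that for $m=2$ one reads $SO(2,k)\otimes_\Z\C$ for $A^-$ and $k^\times_{>0}\otimes_\Z\C$ for $A^+$. Next, let $\Xi^s_j\subseteq k^{\otimes s}$ consist of the tensors on which permutations act by $\mathrm{sgn}^j$ and which are killed by multiplying any two factors together. Then $M(E^0)=0$, and
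\begin{align}
M(S^j)&\cong R_{j+1}\oplus H_*(O_{j+1};\Q)[j] &&(j\geq 0),\label{eq:sph}\\
M(E^j)&\cong\textstyle\bigoplus_{s\geq1}\Xi^s_j\otimes H_*(O_j;\det^{s+1})[js] &&(j\geq1).\label{eq:euc}
\end{align}

\begin{example}
With $U=SO(2,k)\otimes_\Z\Q$, the first groups in dimension three are
\begin{align*}
K_0(E^3_k)&\cong k\oplus(k\otimes U), & K_1(E^3_k)&=0,\\
K_2(E^3_k)&\cong(\Lambda^3k\otimes U)\oplus(k\otimes\Lambda^3U), & K_3(E^3_k)&\cong k\otimes H_3(SO(3,k);\Q).
\end{align*}
The formula for $K_0$ is the algebraic case of the theorem of Sydler and Jessen.
\end{example}

\begin{remark}
Several ingredients of the proof have earlier sources. Flag complexes entered the subject through Dupont \cite{Dup82}, and Cathelineau read them as bar constructions \cite{Cat}. Derived Dehn invariants were built by Campbell--Zakharevich \cite{CZ}; see also \cite{KKMMW}. Multiplying volume by group cohomology classes underlies the traces of \cite{BGMMZ}, and Goncharov used Borel's classes to study algebraic simplices \cite{Gon}. Our main step is to observe that over $k$ all the relevant homology is detected by \emph{multiples} of volume classes and their Galois conjugates. These classes vanish on proper subspaces, and this forces the flag spectral sequence to collapse.
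\end{remark}

\subsection{Connection to Zakharevich's conjecture and algebraic K-theory}\label{sec:connection}

Zakharevich conjectured that $K_1(E^n)=0$. Equivalently, $\Aut(P)$ is perfect for every Euclidean polytope $P$ \cite[Conjecture E]{KLMMS1}.

\begin{maincor}\label{cor:B}
Let $n\geq1$ and let $P\subseteq X^n$ be a non-empty algebraic polytope.
\begin{enumerate}
\item[(i)] $H_*(\Aut_k(P);\Q)$ is the free graded-commutative algebra on the positive-degree part of the sum in Theorem \ref{thm:A}.
\item[(ii)] $K_1(E^n_k)=0$, so $\Aut_k(P)$ is perfect in the Euclidean case. The groups $K_1(S^n_k)$ and $K_1(H^n_k)$ are torsion.
\item[(iii)] If $n=2$ or $n\geq4$, then $K_i(E^n_k)\neq0$ for all $i\geq 0$ other than $1$. The group $K_i(E^3_k)$ is non-zero exactly when $i\geq 0$ is divisible by $2$ or by $3$.
\item[(iv)] The map $K_*(X^n_k)\otimes\Q\to K_*(X^n)\otimes\Q$ is injective. Thus the non-vanishing in (iii) also holds for real polytopes.
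\end{enumerate}
\end{maincor}

We do not settle the conjecture for real polytopes. We prove instead that it contains a well-known problem in algebraic K-theory. For a field $F$, let $K_i^{(w)}(F)$ be the weight $w$ Adams eigenspace of $K_i(F)\otimes\Q$. Beilinson and Soul\'e conjectured that it vanishes when $i>0$ and $2w\leq i$. This is known for $w\leq1$, and the first remaining case, $K_4^{(2)}(F)=0$, is to our knowledge open.

\begin{mainthm}\label{thm:C}
For $n\geq8$ there are surjections
\[
K_1(E^n)\longrightarrow\R\otimes\coker\big(H_4(U(1);\Q)\to H_4(SU(2);\Q)\big)\longrightarrow\R\otimes K_4^{(2)}(\R).
\]
If $K_1(E^n)=0$ for some $n\geq8$, then $K_4^{(2)}(F)=0$ for every field $F$ of characteristic zero.
\end{mainthm}

\section{Flag complexes and Dehn invariants}\label{sec:flags}

In this section we reduce Theorem \ref{thm:A} to the injectivity of two families of maps.

\subsection{The flag spectral sequence}

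Write $X=X^n$ and $G=G(X)$. Let $\Pt(X)$ be the group generated by algebraic polytopes modulo subdivision, with $G$ permuting the generators. Let $\PT(X)$ be the homotopy colimit of the subspaces $U\in\cL$, modulo that of the proper ones. The collection $\cL$ is generated by hyperplanes, and it is admissible in the sense of \cite{KLMMS2} because $k$ is dense in $\R$. We may therefore use the following.

\begin{theorem}\label{thm:input}
\begin{enumerate}
\item[(i)] The spectrum $K(X_k)$ is connective, and $H_*(K(X_k);\Z)\cong H_*(G;\Pt(X))$. The same holds, compatibly, for real polytopes.
\item[(ii)] The reduced homology of $\PT(X)$ is concentrated in degree $n$, and $\widetilde H_n(\PT(X))^t\cong\Pt(X)$ as $G$-modules.
\end{enumerate}
\end{theorem}

For (i) see \cite{Mal,BGMMZ} and, in the restricted setting, \cite[Section 1.3]{KLMMS2}. Part (ii) is \cite[Theorem B]{KLMMS2}; the twist records that apartment classes depend on an orientation of $X$.

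For $U\in\cL$ let $C(U)$ be the complex of rational smooth singular chains. In the Euclidean case we use instead the quasi-isomorphic subcomplex of affine simplices with algebraic vertices. The reduced chains of $\PT(X)$ are then modelled by
\[
\cC(X)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_r=X}C(U_0)[r],
\]
whose differential combines that of $C(U_0)$ with the alternating sum of the maps omitting $U_0,\dots,U_{r-1}$. Similarly, for a non-degenerate quadratic space $V\neq0$ over $k$, let $\cB(V)$ have as basis in degree $r$ the flags of non-degenerate subspaces $0=V_0\subsetneq\dots\subsetneq V_r=V$. Its differential omits $V_1,\dots,V_{r-1}$. Taking derived coinvariants, we put
\[
\cK(X)=(\cC(X)^t)_{hG},\qquad \cS_m=(\cB(k^m)^t)_{hO_m}.
\]
By Theorem \ref{thm:input} we have $K_i(X_k)\otimes\Q\cong H_{i+n}(\cK(X))$.

We filter these complexes by the length $r$. The lowest step of $\cK(X)$ has homology $H^G_*(X;\Q^t)$, and the lowest step of $\cS_m$ has homology $R_m[1]$. This gives maps
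\begin{equation}\label{eq:edge}
M(X^j)\longrightarrow H_*(\cK(X^j)),\qquad R_m[1]\longrightarrow H_*(\cS_m).
\end{equation}

A flag has type $\nu=(j;m_1,\dots,m_r)$ if $\dim U_0=j$ and $\dim U_i-\dim U_{i-1}=m_i$. Since $k$ is real closed, $G$ acts transitively on such flags, with stabiliser $G(X^j)\times\prod O_{m_i}$. Put
\[
T_\nu=M(X^j)\otimes R_{m_1}[1]\otimes\dots\otimes R_{m_r}[1].
\]
By Shapiro's lemma and the K\"unneth theorem, the $E^1$-page of $\cK(X)$ is $\bigoplus_\nu T_\nu$ in the spherical and hyperbolic cases. There we set $\cK'(X)=\cK(X)$. The Euclidean $E^1$-page is larger, and we remove the excess as follows.

\begin{lemma}\label{lem:euclid}
For $n\geq1$ there is a filtered map $\cK'(E^n)\to\cK(E^n)$ which is a quasi-isomorphism of the underlying complexes and which induces the inclusion of $\bigoplus_\nu T_\nu$ on $E^1$-pages. The groups $K_i(E^n_k)$ are rational.
\end{lemma}

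\begin{proof}
Let $\cC_{\mathrm{lin}}$ be the complex spanned by the flags of linear subspaces $U_0\subsetneq\dots\subsetneq U_r=k^n$, where $U_0=0$ is allowed. It is acyclic, since inserting the zero subspace is a contraction. Augmenting $C(U_0)$ and passing to directions defines a filtered map $\cK(E^n)\to(\cC_{\mathrm{lin}}^t)_{hO_n}$. On $E^1$-pages it is induced by the split surjections $G(E^j)\to O_j$, so it is onto with kernel $\bigoplus T_\nu$. Let $\cK'(E^n)$ be its filtered homotopy fibre.

Now repeat the construction over $\Z$. The $E^1$-terms of the fibre are kernels of maps $H_*(k^j\rtimes H;\Z^t)\to H_*(H;\Z^t)$. Each is the abutment of a spectral sequence with terms $H_p(H;(\Lambda^q_\Z k^j)^t)$ for $q\geq1$, and these are $\Q$-vector spaces. So the connective spectrum $K(E^n_k)$ has rational homology groups, and hence rational homotopy groups.
\end{proof}

\subsection{Higher Dehn invariants}

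For $U\subsetneq U'$ in $\cL$, let $U'/U$ denote the normal space of $U$ in $U'$. It is a positive definite quadratic space over $k$.

\begin{definition}\label{def:dehn}
Fix a type $\nu$. If a flag contains a subflag $U_0\subsetneq\dots\subsetneq U_r=X$ of type $\nu$, cut it at the $U_i$; otherwise send it to zero. With the usual Koszul signs this is a $G$-equivariant chain map
\[
\cC(X)\longrightarrow\bigoplus_{U_\bullet\text{ of type }\nu}\cC(U_0)\otimes\cB(U_1/U_0)\otimes\dots\otimes\cB(U_r/U_{r-1}),
\]
because omitting one of the $U_i$ produces a flag that is sent to zero. Passing to derived coinvariants and applying the Shapiro and K\"unneth equivalences gives the \emph{higher Dehn invariant}
\[
D_\nu\colon\cK(X^n)\longrightarrow\cK(X^j)\otimes\cS_{m_1}\otimes\dots\otimes\cS_{m_r}.
\]
\end{definition}

\begin{proposition}\label{prop:criterion}
If the maps \eqref{eq:edge} are injective for all $j$ and $m$, then Theorem \ref{thm:A} holds.
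\end{proposition}

\begin{proof}
Regard $M(X^j)$ and $R_m[1]$ as complexes with zero differential. As we work over a field, there are chain maps $\rho\colon\cK(X^j)\to M(X^j)$ and $\rho\colon\cS_m\to R_m[1]$ which induce left inverses of \eqref{eq:edge}. Define
\[
\Psi=\sum_\nu(\rho\otimes\dots\otimes\rho)\circ D_\nu\colon\ \cK'(X)\longrightarrow\bigoplus_\nu T_\nu,
\]
and filter the target by the length of $\nu$.

Let $\nu$ have length $r$. Then $D_\nu$ kills all flags of length less than $r$, so $\Psi$ is filtered. It also kills the flags of length $r$ whose type is not $\nu$, and it identifies the summand of type $\nu$ with the tensor product of the lowest filtration steps of its target. Hence $\Psi$ induces the identity on $E^1$-pages.

The filtrations are finite, so $\Psi$ is a quasi-isomorphism and identifies the induced filtrations on homology. In particular, a class lies in the $r$th step exactly when it is killed by the $D_\nu$ of length greater than $r$. On that step, the $D_\nu$ of length $r$ read off the components in $T_\nu$. Shifting degrees by $n$ gives the formula in the theorem, and its last assertion is in Lemma \ref{lem:euclid}.
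\end{proof}

\section{The homology of algebraic isometry groups}\label{sec:homology}

In this section we establish \eqref{eq:blocks}--\eqref{eq:euc}, together with cohomology classes that detect these groups. We write $G^0\subseteq G$ for the subgroup of determinant one. When $G^0\neq G$, the group $H_*(G;N^t)$ is the $(-1)$-eigenspace of a reflection acting on $H_*(G^0;N)$, for any complex $N$ of $\Q[G]$-modules.

\subsection{Invariant forms}

Let $W$ be a non-degenerate complex quadratic space of dimension $m$. Let $D(W)$ be the space of real forms of $W$ on which the quadratic form is positive definite. This is the contractible symmetric space $SO(m,\C)/SO(m)$, with tangent space $i\,\mathfrak{so}(m)$. An orthogonal decomposition $W=W'\oplus W''$ gives an inclusion $D(W')\times D(W'')\subseteq D(W)$.

We recall the description of the $SO(W)$-invariant forms on $D(W)$ \cite[Chapter VI]{GHV}. The \emph{transgression} of an invariant polynomial $f$ of degree $d$ is the alternation of
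\[
f(Y_1,[Y_2,Y_3],\dots,[Y_{2d-2},Y_{2d-1}]).
\]
Transgression commutes with restriction to subalgebras, and it kills products of invariant polynomials of positive degree. The invariant forms are closed. They form an exterior algebra on the transgressions $p_i$ of the Pontryagin polynomials, of degree $4i-1$ for $1\leq i\leq\lfloor\frac{m-1}2\rfloor$, and, if $m$ is even, the transgression $e$ of the Pfaffian, of degree $m-1$. A reflection fixes $p_i$ and negates $e$.

\begin{lemma}\label{lem:vanish}
The form $e$ restricts to zero on $D(W')\times D(W'')$ whenever $W'$ and $W''$ are non-zero.
\end{lemma}

\begin{proof}
On $\mathfrak{so}(m')\oplus\mathfrak{so}(m'')$ the Pfaffian is zero if $m'$ is odd, and is a product of two Pfaffians if $m'$ is even.
\end{proof}

Now let $V=k^m$ carry the standard definite or Lorentzian form, and let $W=\C^m$ carry the same form. Let $G$ be $O_m$ or $G(H^{m-1})$ accordingly. Applying $\sigma\in\Sigma$ to matrix entries makes $G$ act on $D(W)$, so the invariant forms give classes $p_{i,\sigma},e_\sigma\in H^*(G^0;\C)$. In the Lorentzian case the volume form of $H^{m-1}$ gives a further class $\vol$.

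\begin{lemma}\label{lem:signs}
We have $p_{i,\bar\sigma}=-p_{i,\sigma}$. Moreover $e_{\bar\sigma}=-e_\sigma$ in the definite case and $e_{\bar\sigma}=e_\sigma$ in the Lorentzian case. In the latter case, $p_i$ restricts to zero on $H^{m-1}\subseteq D(W)$ and $e$ restricts to a non-zero multiple of the volume form.
\end{lemma}

\begin{proof}
In the definite case, complex conjugation is the geodesic symmetry of $D(W)$ at the point $\R^m$, so it negates the invariant forms of odd degree. In the Lorentzian case it is such a symmetry composed with a reflection. This gives the signs.

Hyperbolic space is embedded by $x\mapsto i\R x\oplus x^\perp$. It is fixed by conjugation, so the $p_i$ vanish on it. Its tangent vectors at $x$ are multiples of $v\wedge x$ with $v\perp x$, and $[v\wedge x,w\wedge x]=\pm v\wedge w$. So $e$ evaluates on $v_1,\dots,v_{m-1}$ to a non-zero multiple of $\det(x,v_1,\dots,v_{m-1})$.
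\end{proof}

\subsection{The spherical and hyperbolic cases}

Our arithmetic input is the following theorem. For anisotropic groups it is in \cite[Chapter XIII, \S3]{BW}. In general it follows from \cite{BFG} by letting the set of finite places grow, as in \cite{BY}. We use non-trivial coefficients only for anisotropic groups.

\begin{theorem}\label{thm:BY}
Let $\mathbf G$ be a simply connected semisimple group over a number field $F$, let $G_\infty=\mathbf G(F\otimes\R)$, and let $N$ be a finite-dimensional algebraic representation of $\mathbf G(F\otimes\C)$. Then the natural map
\[
H^*_{\mathrm{cts}}(G_\infty;\C)\otimes_\C N^{G_\infty}\longrightarrow H^*(\mathbf G(F);N)
\]
is an isomorphism. Here $H^*_{\mathrm{cts}}(G_\infty;\C)$ is the algebra of invariant forms on the symmetric space of $G_\infty$.
\end{theorem}

\begin{proposition}\label{prop:orth}
For $m\geq3$, evaluation on monomials in the classes $p_{i,\sigma}$, $e_\sigma$ and $\vol$ identifies $H_*(G^0;\C)$ with the following spaces.
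\[
\begin{array}{c|c|c}
 & m\text{ odd} & m\text{ even}\\ \hline
\text{definite} & P_m & P_m\otimes_\C\Lambda(A^-[m-1])\\
\text{Lorentzian} & P_m\oplus P_m[m-1] & P_m\otimes_\C\Lambda(A^+[m-1])
\end{array}
\]
\end{proposition}

\begin{proof}
Since $k$ is real closed, $\Spin(V)(k)\to G^0$ is onto with kernel of order two. So $H_*(G^0;\C)$ is the colimit of the homology of $\Gamma_F=\Spin(V)(F)$ over the number fields $F\subset k$. By Theorem \ref{thm:BY}, $H^*(\Gamma_F;\C)$ is a tensor product over the infinite places of $F$. A complex place contributes the exterior algebra on the $p_i$ and $e$. A real place contributes $\C$ in the definite case, and the span of $1$ and the hyperbolic volume form in the Lorentzian case.

Suppose that $V$ is definite or $m$ is even. By Lemma \ref{lem:signs}, $H^*(\Gamma_F;\C)$ is the exterior algebra on the classes $p_{i,\sigma}$ and $e_\sigma$, indexed by all embeddings of $F$ and subject only to the sign rules of that lemma. Its dual is the space in the table, formed from the functions on $\Sigma$ that depend only on $\sigma|_F$. Passing to the colimit gives the result.

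In the remaining case there is an extra volume class for each real place of $F$. Choose $a\in F$ which is positive for the given embedding $F\subset\R$ and negative for the other real embeddings, and put $F'=F(\sqrt a)\subset k$. Every real place of $F'$ lies over the given one. So the image of $H^*(\Gamma_{F'};\C)$ in $H^*(\Gamma_F;\C)$ is generated by the $p_{i,\sigma}$ and the single class $\vol$, and the same is true for all larger fields. Only the dual of this subalgebra survives to the colimit.
\end{proof}

For $m=2$ the group $G^0$ is $SO(2,k)$ or $k_{>0}^\times$. It is abelian and a reflection acts on it by inversion. For $m=1$ it is trivial. Taking eigenspaces of a reflection now proves \eqref{eq:blocks}.

For $j\geq1$ the volume form of $S^j$ is an $SO(j+1,k)$-invariant cocycle which generates the top cohomology. The Leray--Hirsch theorem gives
\begin{equation}\label{eq:LH}
H^*_{G^0}(S^j;\C)=H^*(G^0;\C)\oplus H^*(G^0;\C)\cdot\vol .
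\end{equation}
As reflections negate $\vol$, this implies \eqref{eq:sph}. For $j=0$ both sides of \eqref{eq:sph} are $\Q$.

\subsection{The Euclidean case}

Let $j\geq1$ and $G^0=k^j\rtimes SO(j,k)$. For $\sigma\in\Sigma$, the formula
\[
\vol_\sigma(x_0,\dots,x_j)=\tfrac1{j!}\,\sigma\big(\det(x_1-x_0,\dots,x_j-x_0)\big)
\]
defines a $G^0$-invariant cocycle on $C(E^j)$, and hence a class in $H^j(G^0;\C)$. Its restriction to the translations is the alternating form $\sigma\circ\det$.

\begin{proposition}\label{prop:euc}
Formula \eqref{eq:euc} holds. Every non-zero element of $M(E^j)$ pairs non-trivially with a class $x\cdot\vol_{\sigma_1}\cdots\vol_{\sigma_s}$, where $s\geq1$ and $x\in H^*(SO(j,k);\C)$.
\end{proposition}

\begin{proof}
Dilation by $2$ acts on the $q$th row of the Hochschild--Serre spectral sequence by $2^q$. So the spectral sequence collapses, and
\[
H_*(G^0;\Q)=\textstyle\bigoplus_q H_*(SO(j,k);\Lambda^q_\Q k^j)[q].
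\]
The wedge product of $s$ copies of the $k$-valued form $\det$ is a map $\Lambda^{js}_\Q k^j\to k^{\otimes s}$. Identify $k^{\otimes s}\otimes\C$ with the locally constant functions on $\Sigma^s$. This map then has components $(\sigma_1\det)\wedge\dots\wedge(\sigma_s\det)$, so it lands in $\Xi^s_j$. We claim that the sum of these maps,
\[
\delta\colon\Lambda^*_\Q k^j\longrightarrow\textstyle\bigoplus_{s\geq0}\Xi^s_j[js],
\]
induces an isomorphism on $H_*(SO(j,k);-)$.

It suffices to check this after tensoring with $\C$ and replacing $k$ by a number field $F$. We use the group $\Gamma_F=\Spin(j,F)$ if $j\geq3$, and $\Gamma_F=SO(j,F)$ otherwise. We have
\[
\Lambda^*_\Q(F^j)\otimes\C=\textstyle\bigotimes_{\sigma\colon F\to\C}\Lambda^*_\C(\C^j),
\]
and $\Lambda^q\C^j$ contains a trivial representation of $SO(j,\C)$ only for $q=0$ and $q=j$. Thus $\delta$ is exactly the projection onto the trivial isotypic part for $\prod_\sigma SO(j,\C)$. For $j\geq3$, the other summands have no $\Gamma_F$-homology by Theorem \ref{thm:BY}. For $j=2$ they are non-trivial characters. These remain non-trivial on the abelian group $\Gamma_F$, which is Zariski dense because $SO(2)$ is a rational variety, so again they have no homology. For $j=1$ there are no other summands. This proves the claim.

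A reflection acts on $\Xi^s_j$ by $(-1)^s$, and $M(E^j)$ is the anti-invariant part of the summands with $s\geq1$. This gives \eqref{eq:euc}. By multiplicativity of the spectral sequence, the class $x\cdot\vol_{\sigma_1}\cdots\vol_{\sigma_s}$ pairs with $H_*(SO(j,k);\Q)\otimes\Xi^s_j$, up to sign, by applying $x$ and evaluating at $(\sigma_1,\dots,\sigma_s)$. These functionals separate points.
\end{proof}

\section{Extending volume classes}

In this section we prove Theorem \ref{thm:A} and Corollary \ref{cor:B}.

\subsection{Extendable classes}

Let $\mathcal A$ be one of the complexes $\cC(X)$ and $\cB(V)[-1]$, and let $\mathcal A_0$ be its lowest filtration step, namely $C(X)$ or $\Q$.

\begin{definition}
A class in the $G^0$-equivariant complex cohomology of $\mathcal A_0$ is \emph{extendable} over $\mathcal A$ if it is the restriction of an equivariant class of $\mathcal A$.
\end{definition}

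The extendable classes form a submodule over $H^*(G^0;\C)$. A homology class of $\mathcal A_0$ which pairs non-trivially with an extendable class has non-zero image in $H_*(G^0;\mathcal A)$.

\begin{lemma}\label{lem:ext-vol}
For $j\geq1$, the classes $\vol$ for $S^j$ and $H^j$, and the classes $\vol_\sigma$ for $E^j$, are extendable over $\cC(X^j)$.
\end{lemma}

\begin{proof}
Each is represented by an invariant cocycle on $C(X^j)$ which vanishes on $C(U)$ for every proper $U\in\cL$. Its extension by zero is therefore an invariant cocycle on $\cC(X^j)$.
\end{proof}

\begin{lemma}\label{lem:ext-euler}
Let $V$ be definite or Lorentzian of even dimension $m$. If $m\geq4$, the classes $e_\sigma$ are extendable over $\cB(V)[-1]$. If $m=2$, every class of positive degree is. The same classes are extendable over $\cC(S^{m-1})$ or $\cC(H^{m-1})$, respectively.
\end{lemma}

\begin{proof}
If $m=2$, the obstruction to extending a class is its restriction to the stabilisers of the non-degenerate lines, and these are finite.

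Let $m\geq4$ and $W=V\otimes_{k,\sigma}\C$. A flag of non-degenerate subspaces of $V$ determines an orthogonal decomposition $W=W_1\oplus\dots\oplus W_r$. In $\cB(V)$, replace the summand $\Q$ belonging to this flag by the smooth singular chains of $\prod_i D(W_i)$. Omitting a subspace merges two adjacent factors, and we use the resulting inclusion as the face map. All these spaces are contractible, so the new complex maps to $\cB(V)$ by an equivariant filtered quasi-isomorphism. Its lowest step is the chain complex of $D(W)$. By Lemma \ref{lem:vanish}, integration of $e$ on that step extends by zero to an invariant cocycle.

For the last statement, pull back along the map $\cC(X^{m-1})\to\cB(V)[-1]$ that augments $C(U_0)$ and replaces each subspace by its linear span.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:criterion}, it suffices to show that every non-zero element $z$ of $R_m$ or $M(X^j)$ pairs non-trivially with an extendable class. For $j=0$ there are no proper subspaces and so nothing to prove. In all other cases $z$ is anti-invariant under reflections.

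Suppose that $z$ lies in $R_m$ or $M(H^{m-1})$. If $m=2$ then $z$ has positive degree, and Lemma \ref{lem:ext-euler} applies. If $m\geq3$ then $z$ pairs non-trivially with one of the monomials of Proposition \ref{prop:orth}. Since reflections fix the $p_{i,\sigma}$, this monomial is divisible by some $e_\sigma$ or by $\vol$. It is therefore extendable by Lemmas \ref{lem:ext-vol} and \ref{lem:ext-euler}.

Suppose that $z\in M(S^j)$. The second summand of \eqref{eq:LH} is extendable. If $z$ pairs trivially with it, then $z$ has non-zero image in $R_{j+1}$. We then conclude by the previous case and the last statement of Lemma \ref{lem:ext-euler}.

Finally, if $z\in M(E^j)$, we combine Proposition \ref{prop:euc} with Lemma \ref{lem:ext-vol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:B}]
By Tarski's theorem, a first-order condition over $k$ that has a solution in $\R$ has one in $k$. Suppose that a cycle in the bar complex for $H_*(G;\Pt(X))$ bounds over $\R$. The bounding chain involves finitely many isometries and convex polytopes, and the equation for its boundary is a first-order condition on their coordinates. So the cycle bounds over $k$. This proves (iv).

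In the same way, a scissors congruence or scissors embedding between algebraic polytopes exists over $k$ if it exists over $\R$. Hence the axioms verified in \cite{KLMMS1} for the three real geometries also hold over $k$. By \cite[Corollary 4.5]{KLMMS1} we get $H_*(\Aut_k(P);\Z)\cong H_*(\Omega_0^\infty K(X_k);\Z)$. This proves (i), and identifies $K_1(X_k)$ with the abelianisation of $\Aut_k(P)$.

By \eqref{eq:blocks}--\eqref{eq:euc}, the factors $R_m[1-m]$ and $M(X^j)[-j]$ vanish in negative degrees and in degree $1$. For $M(E^j)[-j]$, the only candidates in degree $1$ involve $H_1(O_j;\Q)$ or $H_0(O_1;\Q^t)$, and both are zero. This proves (ii).

For (iii), note that $R_2[-1]$ is non-zero in every even degree $\geq 0$. The space $M(E^2)[-2]$ is non-zero in every even degree (take $s=1$) and in every odd degree $\geq3$ (take $s=2$). So the type $(2;2,\dots,2)$ settles even $n$. The space $M(E^3)[-3]$ is non-zero exactly in the degrees $0,3,6,\dots$, so the type $(3;2,\dots,2)$ settles odd $n\geq5$. For $n=3$ only the types $(3)$ and $(1;2)$ contribute, and the latter does so exactly in even degrees.
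\end{proof}

\section{Real polytopes and the Beilinson--Soul\'e conjecture}

In this section we prove Theorem \ref{thm:C}. From now on the complexes $\cB(V)$ and $\cS_m$ and the groups $R_m$ are formed over $\R$. We let the group $S=SU(2)$ of unit quaternions act on $\HH=\R^4$ from the left, and we put
\[
Q=\coker\big(H_4(U(1);\Q)\to H_4(S;\Q)\big).
\]
We use the following classical results; see \cite{Dup01} and \cite{DS}. The vanishing of $H_2$ in (ii) is the homological form of Sydler's theorem.

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item[(i)] $H_1(S;\Q)=0$, and $H_2(U(1);\Q)\to H_2(S;\Q)$ is onto.
\item[(ii)] The groups $H_0(S;\mathfrak{su}(2))$ and $H_2(S;\mathfrak{su}(2))$ vanish, and the map $H_1(U(1);\mathfrak u(1))\to H_1(S;\mathfrak{su}(2))$ is onto.
\end{enumerate}
\end{theorem}

\subsection{A relation in dimension eight}

Let $v\in\Lambda_\R^4\HH$ be the volume element. For $n\geq8$, let $J\subseteq H_4(O(n);\Lambda_\R^4\R^n)$ be the image of
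\[
H_4\big(O(n-2)\times O(2);\ \Lambda^2_\R\R^{n-2}\otimes_\R\Lambda^2_\R\R^2\big).
\]
It does not depend on the choice of the plane $\R^2$, since inner automorphisms act trivially on homology.

\begin{lemma}\label{lem:eight}
For $\xi\in H_4(S;\Q)$, the image of $\xi\otimes v$ under $S\subset O(4)\subset O(n)$ lies in $J$.
\end{lemma}

\begin{proof}
We may take $n=8$. Let $\omega_1,\omega_2,\omega_3\in\Lambda^2\HH$ correspond to left multiplication by the three imaginary units. They span a copy of $\mathfrak{su}(2)$, and we orient $\HH$ so that $\omega_a\wedge\omega_a=2v$. The circle $U(1)$ preserves two orthogonal planes in $\HH$, whose area elements $\alpha,\beta$ satisfy $\omega_1=\alpha+\beta$ and $v=\alpha\wedge\beta$.

Let $S$ act diagonally on $\HH^2=\R^8$, and use primes to distinguish the two summands. Each $\phi\in(\Lambda^4\HH^2)^S$ gives a class $\xi\langle\phi\rangle\in H_4(O(8);\Lambda^4\R^8)$, linear in $\phi$. The compact group $Sp(2)$, acting from the right, commutes with $S$. Hence $\xi\langle g\phi\rangle=\xi\langle\phi\rangle$ for $g\in Sp(2)$, and $\xi\langle\phi\rangle$ depends only on the orthogonal projection of $\phi$ to the $(S\times Sp(2))$-invariants. By the first fundamental theorem for the symplectic group, the $Sp(2)$-invariants in $\Lambda^*\HH^2$ are generated by the $\omega_a'+\omega_a''$. So the $(S\times Sp(2))$-invariants of degree four are spanned by the quaternionic four-form
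\[
\sum_a(\omega_a'+\omega_a'')^2=6v'+6v''+2\Phi,\qquad\Phi=\sum_a\omega_a'\wedge\omega_a''.
\]
The element $\Phi$ is not orthogonal to this form. Therefore $\xi\langle v'\rangle$ is a multiple of $\xi\langle\Phi\rangle$.

We compute both classes by factoring through $S\times S$. The class $\xi\langle\Phi\rangle$ comes from
\[
\textstyle\bigoplus_a H_a(S;\mathfrak{su}(2))\otimes_\R H_{4-a}(S;\mathfrak{su}(2)).
\]
By Theorem \ref{thm:classical}(ii), only $a=1$ and $a=3$ contribute, and the factor of degree one comes from $U(1)$ with coefficients in $\R(\alpha+\beta)$. The terms with $\alpha$ and with $\beta$ each lie in $J$. So $\xi\langle\Phi\rangle\in J$, and hence $\xi\langle v'\rangle\in J$.

By Theorem \ref{thm:classical}(i), the diagonal image of $\xi$ is $\xi\times1+1\times\xi+\sum\eta_i\times\zeta_i$, where the $\eta_i$ come from $H_2(U(1);\Q)$. Tensor this with $v'$. The second term gives zero because $H_0(O(4);\Lambda^4\R^4)=0$. The terms $\eta_i\times\zeta_i$ give elements of $J$ because $v=\alpha\wedge\beta$. The first term gives the class in the statement, which therefore lies in $J$.
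\end{proof}

\subsection{Realising classes by Dehn invariants}

\begin{lemma}\label{lem:S4}
There is a map $H_5(\cS_4)\to Q$ whose composite with $H_4(S;\Q)\to H_4(O(4);\Q^t)\to H_5(\cS_4)$ is the projection.
\end{lemma}

\begin{proof}
We have $R_1=R_3=0$, because in odd dimensions the central element $-1$ has determinant $-1$. Also $R_2$ is concentrated in odd degrees, so $R_2\otimes R_2$ vanishes in degree $3$. The length filtration therefore shows that $H_5(\cS_4)$ is the quotient of $H_4(O(4);\Q^t)$ by the image of $H_4(SO(2)\times SO(2);\Q)$.

Under the double cover $S\times S\to SO(4)$, the group $H_4(O(4);\Q^t)$ becomes the sign coinvariants of $H_4(S\times S;\Q)$ for the exchange of the factors. The difference of the two projections maps it to $H_4(S;\Q)$. This map sends $\xi\times1$ to $\xi$, and sends classes from the maximal torus to classes from $U(1)$.
\end{proof}

For $1\leq q\leq n$, let $\cD^q$ be the complex
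\[
\cD^q=\bigoplus_{U_0\subsetneq\dots\subsetneq U_r=\R^n}\Lambda^q_\R U_0\,[r],
\]
indexed by flags of linear subspaces. Dupont's form of the classification of polytopes up to translational scissors congruence \cite{Dup82}, \cite[Chapters 3 and 4]{Dup01} says that $\cD^q$ has homology only in degree $n-q$, and that
\[
H_0(\R^n;\Pt(E^n))\cong\textstyle\bigoplus_q H_{n-q}(\cD^q)^t
\]
as $O(n)$-modules.

\begin{proposition}\label{prop:onto}
For $n\geq8$ there is a surjection $K_1(E^n)\to\R\otimes Q$.
\end{proposition}

\begin{proof}
Put $q=n-4$. The spectrum $K(E^n)$ is rational \cite{Mal}, so $K_1(E^n)=H_1(\R^n\rtimes O(n);\Pt(E^n))$. The Hochschild--Serre edge map in degree one is surjective. By Dupont's theorem, $K_1(E^n)$ therefore surjects onto
\[
H_1(O(n);H_4(\cD^q)^t)=H_5(O(n);(\cD^q)^t).
\]
Cutting flags at their $q$-dimensional member gives a chain map $\cD^q\to\bigoplus_{\dim U=q}\Lambda^q_\R U\otimes\cB(U^\perp)$. Together with Lemma \ref{lem:S4} it induces an $\R$-linear map
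\[
\theta\colon H_5(O(n);(\cD^q)^t)\longrightarrow H_0(O(q);\R)\otimes H_5(\cS_4)\longrightarrow\R\otimes Q.
\]
It remains to show that $1\otimes[\xi]$ is in the image of $\theta$ for every $\xi\in H_4(S;\Q)$.

Filter $\cD^q$ by length and identify $(\Lambda^q\R^j)^t$ with $\Lambda^{j-q}\R^j$. The differential into the zeroth column of the spectral sequence is
\[
d^1\colon\bigoplus_{q\leq j<n}H_*(O(j);\Lambda^{j-q}\R^j)\otimes R_{n-j}\longrightarrow H_*(O(n);\Lambda^4\R^n).
\]
Up to sign, it is given by block sum and wedge product with the volume element of $\R^{n-j}$. It sends the element $1\otimes\xi$ of the summand $j=q$ to $\pm\,\xi\otimes v$. In degree four, the image of the summand $j=n-2$ is $J$. By Lemma \ref{lem:eight} there is therefore a $y$ in the latter summand with $d^1(1\otimes\xi-y)=0$.

No further differentials leave the first column, so $1\otimes\xi-y$ is the leading term of a cycle supported on flags of length at most one. The cutting map kills all such flags except those with $\dim U_0=q$. Hence $\theta$ sends this cycle to $1\otimes[\xi]$.
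\end{proof}

\subsection{Passing to algebraic K-theory}

A representation $\rho$ of a group $\Gamma$ over a field $F$ gives a map $\Sigma^\infty B\Gamma_+\to K(F)$, and so a map $\rho_*\colon H_*(\Gamma;\Q)\to K_*(F)\otimes\Q$. This is additive in $\rho$, takes external tensor products to products, and commutes with Adams operations \cite[Chapter IV]{Wei}. Let
\[
c(\rho)\colon H_4(\Gamma;\Q)\longrightarrow K_4^{(2)}(F)
\]
be its weight two component in degree four. Rational K-theory is injective along field extensions, and a product of four units has weight four. Hence $c(\rho)=0$ if $\rho$ becomes a sum of characters over an extension of $F$.

\begin{proposition}\label{prop:K4}
The representation of $S$ on $\R^4$ induces a surjection $Q\to K_4^{(2)}(\R)$.
\end{proposition}

\begin{proof}
The map kills the image of $H_4(U(1);\Q)$ by the preceding remark. We prove surjectivity in three steps.

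First, $c$ is onto for the standard representation of $GL_2(\R)$. Rognes' rank filtration $F_jK$ of $K(\R)$ \cite{Rog} is natural in the graded $E_\infty$-space $\coprod BGL_j(\R)$, and the homology of $F_jK/F_{j-1}K$ is the $E_\infty$-homology of that space in rank $j$; see \cite{GKRW,KRS}. In rank $1$ this is $H_*(GL_1)$. In rank $2$ it is $H_*(GL_2,N)$, where $N$ is the group of monomial matrices. Galatius, Kupers and Randal-Williams proved that for $j\geq2$ it vanishes rationally in degrees at most $2j-2$ \cite{GKRW}. So $\pi_4(F_2K)\to K_4(\R)$ is rationally onto.

The inverse transpose acts on the filtration, and it acts on $K_4^{(w)}(\R)$ by $(-1)^w$. An element of weight two thus has an invariant lift to $\pi_4(F_2K)\otimes\Q$. The inverse transpose acts by $-1$ on $H_3(N;\Q)$, so the image of this lift in $H_4(GL_2,N;\Q)$ comes from $H_4(GL_2;\Q)$. The remainder comes from $H_4(GL_1;\Q)$, which has weight four.

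Second, $c$ is onto for the standard representation of $O(4)$. The subgroup $\R^\times_{>0}\times SL_2(\R)$ has index two in $GL_2(\R)$. A class with a factor of positive degree from $\R^\times_{>0}$ maps into $K_1\cdot K_3$, which has weights at least three. So $c$ is onto for the standard representation $\rho$ of $SL_2(\R)$. Since $\mathrm{Sym}^2\rho=\psi^2\rho+1$, we have $c(\mathrm{Sym}^2\rho)=4c(\rho)$. Hence $c$ is onto for $O^+(2,1)$, and so for $O^+(m,1)$ with $m\geq2$. B\"okstedt, Brun and Dupont proved that $H_i(O(m))\to H_i(O^+(m,1))$ is an isomorphism for $i<m$ \cite{BBD}. Sah proved that $H_i(O(m))\to H_i(O(m+1))$ is onto for $i\leq m$ \cite{Sah}. Together these give the claim.

Third, $H_4(O(4);\Q)$ is a quotient of $H_4(S\times S;\Q)$. By Theorem \ref{thm:classical}(i), the latter is spanned by classes from the two factors and from the maximal torus. The two factors are conjugate in $O(4)$, and $c$ vanishes on the torus.
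\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The surjections are those of Propositions \ref{prop:onto} and \ref{prop:K4}. It remains to show that $K_4^{(2)}(\R)=0$ implies $K_4^{(2)}(F)=0$ for all $F$ of characteristic zero.

By injectivity along field extensions and continuity, it suffices to take a smooth connected affine variety $Y$ over $\overline\Q$ and a class $x\in K_4^{(2)}(Y)$, and to show that $x$ vanishes at the generic point. Let $\overline Y$ be the conjugate variety. A non-zero regular function on $Y\times\overline Y$ gives a non-zero real analytic function of $y\in Y(\C)$ by evaluation at $(y,\bar y)$. There are only countably many such functions, so we can choose $y$ such that $(y,\bar y)$ is a generic point of $Y\times\overline Y$.

The class $x(y)+\overline{x(y)}\in K_4^{(2)}(\C)$ is the image of the transfer of $x(y)$ to $\R$, so it is zero. Hence $\mathrm{pr}_1^*x+\mathrm{pr}_2^*\bar x$ vanishes on a non-empty open subset of $Y\times\overline Y$. Specialising the second coordinate shows that $x$ agrees generically with an element of $K_4(\overline\Q)\otimes\Q$. This group is zero by Borel's theorem.
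\end{proof}

\section{A question about real polytopes}

By the Solomon--Tits theorem, $H_{m+1}(\cS_m)$ is the first homology group of $O(m)$ with coefficients in the twisted Steinberg module. The proof of Theorem \ref{thm:C} uses only the case $m=4$ of the Dehn invariants
\[
K_1(E^n)\longrightarrow\R\otimes H_{m+1}(\cS_m),\qquad 0<m<n.
\]
Over $k$ the targets vanish for all $m$, by the argument that proves Theorem \ref{thm:A}.

\begin{question}
Are these Dehn invariants jointly injective on $K_1(E^n)$? Do the groups $H_{m+1}(\cS_m)$ vanish over $\R$?
\end{question}

Positive answers to both parts would prove Zakharevich's conjecture. By Lemma \ref{lem:S4} and Proposition \ref{prop:K4}, the second part for $m=4$ already implies that $K_4^{(2)}(\R)=0$.

\begin{thebibliography}{KLMMS2}

\bibitem[BBD]{BBD} M. B\"okstedt, M. Brun, J. Dupont, \emph{Homology of $O(n)$ and $O^1(1,n)$ made discrete: an application of edgewise subdivision}, J. Pure Appl. Algebra 123 (1998).

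\bibitem[BFG]{BFG} D. Blasius, J. Franke, F. Grunewald, \emph{Cohomology of $S$-arithmetic subgroups in the number field case}, Invent. Math. 116 (1994).

\bibitem[BGMMZ]{BGMMZ} A. M. Bohmann, T. Gerhardt, C. Malkiewich, M. Merling, I. Zakharevich, \emph{A trace map on higher scissors congruence groups}, Int. Math. Res. Not. (2024).

\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BY]{BY} A. Borel, J. Yang, \emph{The rank conjecture for number fields}, Math. Res. Lett. 1 (1994).

\bibitem[Cat]{Cat} J.-L. Cathelineau, \emph{Scissors congruences and the bar and cobar constructions}, J. Pure Appl. Algebra 181 (2003).

\bibitem[CZ]{CZ} J. Campbell, I. Zakharevich, \emph{Hilbert's third problem and a conjecture of Goncharov}, arXiv:1910.07112.

\bibitem[DS]{DS} J. Dupont, C.-H. Sah, \emph{Homology of Euclidean groups of motions made discrete and Euclidean scissors congruences}, Acta Math. 164 (1990).

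\bibitem[Dup82]{Dup82} J. Dupont, \emph{Algebra of polytopes and homology of flag complexes}, Osaka J. Math. 19 (1982).

\bibitem[Dup01]{Dup01} J. Dupont, \emph{Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem[GHV]{GHV} W. Greub, S. Halperin, R. Vanstone, \emph{Connections, curvature, and cohomology}, Vol. III, Academic Press, 1976.

\bibitem[GKRW]{GKRW} S. Galatius, A. Kupers, O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, Duke Math. J. (2025).

\bibitem[Gon]{Gon} A. Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. 12 (1999).

\bibitem[KKMMW]{KKMMW} I. Klang, J. Kuijper, C. Malkiewich, D. Mehrle, T. Wittich, \emph{Higher spherical scissors congruence I: Hopf algebra}, preprint.

\bibitem[KLMMS1]{KLMMS1} A. Kupers, E. Lemann, C. Malkiewich, J. Miller, R. J. Sroka, \emph{Scissors automorphism groups I: Homological stability and K-theory}, arXiv:2408.08081.

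\bibitem[KLMMS2]{KLMMS2} A. Kupers, E. Lemann, C. Malkiewich, J. Miller, R. J. Sroka, \emph{Scissors automorphism groups II: Solomon--Tits theorems}, arXiv preprint, 2026.

\bibitem[KRS]{KRS} A. Kupers, D. Rudenko, I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem[Mal]{Mal} C. Malkiewich, \emph{On higher scissors congruence}, arXiv:2210.08082.

\bibitem[Rog]{Rog} J. Rognes, \emph{A spectrum level rank filtration in algebraic K-theory}, Topology 31 (1992).

\bibitem[Sah]{Sah} C.-H. Sah, \emph{Homology of classical Lie groups made discrete, I}, Comment. Math. Helv. 61 (1986).

\bibitem[Wei]{Wei} C. Weibel, \emph{The K-book}, Amer. Math. Soc., 2013.

\bibitem[Zak]{Zak} I. Zakharevich, \emph{Scissors congruence as K-theory}, Homology Homotopy Appl. 14 (2012).

\end{thebibliography}

\end{document}
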